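\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\AT}{C_{\rm AT}}
\newcommand{\fam}[1]{[\![#1]\!]}
\DeclareMathOperator{\ent}{Ent}
\DeclareMathOperator{\osc}{osc}

\title{Weak spatial mixing on the tree implies log-Sobolev inequalities on locally tree-like graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

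\begin{document}
\maketitle

\begin{abstract}
We consider spin and particle systems with an arbitrary state space and an arbitrary bounded pair interaction, on graphs of fixed degree. Suppose that the model is in the uniqueness regime on the regular tree, and that the critical point of its Bethe free energy is non-degenerate. We prove that entropy then tensorises, with a constant independent of the volume, on all regular graphs of large girth and on random regular graphs. This gives uniform log-Sobolev inequalities for Langevin dynamics and $O(N\log N)$ mixing for Glauber dynamics. No convexity, monotonicity, correlation inequality or strong spatial mixing is assumed. For the XY model on random regular graphs of any fixed degree, we deduce that a uniform log-Sobolev inequality holds if and only if the temperature is above the critical one. The proof constructs an interacting jump process that switches off the interaction in finite time, and transports the inequality along it.
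\end{abstract}

\section{Introduction}

Let $(S,\alpha)$ be a standard Borel probability space, let $W:S\times S\to\R$ be bounded, measurable and symmetric, and fix a temperature $T>0$. To a graph $G$ on $\{1,\dots,N\}$ with edge set $E$ we associate the probability measure
\begin{equation}\label{e:measure}
m^G_T(dx)\propto\exp\Big[-\frac1T\sum_{ij\in E}W(x_i,x_j)\Big]\prod_{i=1}^N\alpha(dx_i).
\end{equation}
If $S$ is $\R^d$ or a compact manifold, $\alpha(da)\propto e^{-V(a)}da$, and the potentials are smooth, this is the equilibrium of the Langevin dynamics
\[
dX^i_t=-\Big[\nabla V(X^i_t)+\frac1T\sum_{j\sim i}\nabla_1W(X^i_t,X^j_t)\Big]dt+\sqrt2\,dB^i_t .
\]
Its speed of relaxation is measured by the log-Sobolev constant $\gamma^G_{\rm LS}(T)$, the largest $\gamma$ such that $\ent_{m^G_T}(F^2)\le\frac2\gamma\E_{m^G_T}[|\nabla F|^2]$ for all test functions $F$.

We study a stronger property, which makes sense on any state space. For a probability measure $\nu$ on $S^N$, let $\nu_i$ be the conditional law of $x_i$ given the other spins. The \emph{approximate tensorisation constant} $\AT(\nu)$ is the smallest $C$ such that
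\begin{equation}\label{e:AT}
\ent_\nu(F)\le C\sum_{i=1}^N\E_\nu\big[\ent_{\nu_i}(F)\big]\qquad\text{for all bounded }F\ge0 .
\end{equation}
The problem is to decide from equilibrium information alone whether these constants are uniform in $N$.

\medskip

On the complete graph, with $W$ divided by $N$, the relevant information is the mean-field free energy. Bauerschmidt, Bodineau and Dagallier \cite{BBD25} derived uniform log-Sobolev inequalities from conditions on a coarse grained version of this functional. Monmarch\'e \cite{Mon} then obtained, for a class of models with a unique minimiser, a qualitative form of the equivalence conjectured in \cite{DGPS}. The paper \cite{BBD25} also treats quadratic interactions on random graphs of diverging degree, and in its Section~1.2 raises the problem of the critical behaviour when the degree stays finite. At fixed degree the transition is no longer located by the mean-field free energy. Its role is taken by the model on the regular tree and by the Bethe free energy \cite{DMS}.

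The passage from the tree to the dynamics on finite graphs has mostly relied on one of two additional inputs. The first is monotonicity or a correlation inequality, as for the Ising model \cite{MS,BD} and the random-cluster model \cite{BG}. The second is decay of correlations under \emph{all} pinnings or external fields, as in the classical theory on $\Z^d$ \cite{SZ} and in spectral independence \cite{CLV}. The general result closest to ours is of this second kind. It is due to Chen, Liu, Mani and Moitra \cite{CLMM}, who deduce optimal mixing on graphs of large girth from strong spatial mixing and decay of influences on pinned trees. See \cite{CL} for a recent spectral criterion at girth five.

Pinning can, however, push a model out of its uniqueness regime. Blanca, Gheissari, Park and Zhang \cite{BGPZ} recently proved rapid mixing throughout uniqueness for the Potts model, and they exhibit pinnings on random regular graphs for which spectral independence fails within this regime.

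We show that neither input is needed. For every model of the form \eqref{e:measure}, weak spatial mixing on the unpinned tree implies \eqref{e:AT} uniformly on locally tree-like graphs.

\medskip

The proof has three parts.
\begin{enumerate}
\item After normalising the model around the solution of the Bethe equation, we interpolate the edge weight linearly to $1$. The whole path stays in the uniqueness regime, because deleting an edge is then the same as averaging over boundary conditions.
\item By a computation on the tree, we construct a single-site jump process whose law follows this path up to an error. The bounds on its rates do not depend on the girth, while the error vanishes as the girth grows.
\item We show that \eqref{e:AT} can be pulled back along such a process. At the final time only the error is left, and it is a weak perturbation of a product measure.
\end{enumerate}
The third part is analogous to the criterion based on the Polchinski flow \cite{BBD24}. The difference is that our noise interacts, and is designed to keep the renormalised potential close to an explicit one. Following a path of models by a quasi-local evolution is the idea behind quasi-adiabatic continuation \cite{HW} and trivialising maps \cite{Lus}, and a log-Sobolev inequality for quantum systems is transported along a unitary flow in \cite{CDL}. We also borrow the iteration of block conditional expectations from \cite{SZ}, and the semigroup approach to \eqref{e:AT} from \cite{CMT}.

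\subsection{General interactions}

Fix a degree $\Delta\ge3$ and write $b=\Delta-1$. Consider the model on the $\Delta$-regular tree, with prescribed spins at distance $R$ from the root. Let $\epsilon_R$ be the supremum, over pairs of such boundary conditions, of the total variation distance between the two laws of the root spin. The \emph{uniqueness regime} is the set of parameters for which $\epsilon_R\to0$.

\begin{assumption}[Weak spatial mixing on the tree]\label{a:wsm}
There are $c,C>0$ such that $\epsilon_R\le Ce^{-cR}$ for all $R\ge1$.
\end{assumption}

This assumption removes from the uniqueness regime only its degenerate points. To make this precise, recall that the Bethe free energy of a symmetric law $\rho$ on $S^2$ with marginal $\rho_1$ is
\[
\frac\Delta2\Big[\frac1T\int W\,d\rho+H(\rho|\alpha^{\otimes2})\Big]-b\,H(\rho_1|\alpha),
\]
where $H$ is the relative entropy. Its critical points are $\rho\propto e^{-W/T}(h^b\alpha)^{\otimes2}$, where the bounded positive function $h$ solves the Bethe equation
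\begin{equation}\label{e:bethe}
h(a)\propto\int e^{-W(a,a')/T}h(a')^b\,\alpha(da').
\end{equation}
Given a solution, define a probability measure $\pi$ and a symmetric kernel $K$ by
\begin{equation}\label{e:K}
\pi\propto h^\Delta\alpha,\qquad K(a,a')\propto\frac{e^{-W(a,a')/T}}{h(a)h(a')},\qquad\int K(a,a')\,\pi(da')=1 .
\end{equation}
Let $\theta$ be the norm of the Markov operator $K$ on the mean zero functions of $L^2(\pi)$. The inequality $b\theta<1$ says that the critical point is non-degenerate, in the sense that it is strictly stable under both uniform and staggered perturbations.

\begin{lemma}\label{l:equiv}
In the uniqueness regime, \eqref{e:bethe} has exactly one solution up to scaling, and $b\theta\le1$. Assumption~\ref{a:wsm} holds if and only if the model is in the uniqueness regime and $b\theta<1$.
\end{lemma}

Call a graph \emph{$R$-tree-like} if none of its balls of radius $R$ contains more than one cycle. This includes all graphs of girth larger than $2R+1$. Let $\bbP_N$ be the uniform law on $\Delta$-regular graphs $G_N$ with $N$ vertices ($N\Delta$ even). For fixed $R$, the graph $G_N$ is $R$-tree-like with probability tending to $1$, see e.g.\ \cite{LS}.

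\begin{theorem}\label{t:main}
Under Assumption~\ref{a:wsm} there are $R_0,C<\infty$, depending only on $\alpha,W,T,\Delta$, such that
\[
\AT(m^G_T)\le C\qquad\text{for every $R_0$-tree-like $\Delta$-regular graph }G .
\]
In particular $\bbP_N[\AT(m^{G_N}_T)\le C]\to1$. If $\int e^{-W(a,a')/T}\alpha(da')$ does not depend on $a$, the bound holds for all $R_0$-tree-like graphs of maximum degree at most $\Delta$.
\end{theorem}

The radius $R_0$ does not grow with $N$, and the graph need not be an expander.

\begin{corollary}\label{c:lsi}
Let $G$ and $C$ be as in Theorem~\ref{t:main}.
\begin{itemize}
\item[(i)] If $\alpha$ satisfies a log-Sobolev inequality with constant $\gamma_\alpha$, then $\gamma^G_{\rm LS}(T)\ge C^{-1}\gamma_\alpha e^{-\Delta\osc(W)/T}$.
\item[(ii)] If $S$ is finite and $\alpha$ has full support, the Glauber dynamics mixes in $O(N\log N)$ steps.
\end{itemize}
\end{corollary}

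\subsection{Critical temperatures in examples}

The XY model has $S=\R/2\pi\Z$, uniform $\alpha$, and $W(a,a')=-\cos(a-a')$. With $I_k$ the modified Bessel functions, define $T_c(\Delta)$ by
\[
(\Delta-1)\,\frac{I_1(1/T_c)}{I_0(1/T_c)}=1 .
\]

\begin{theorem}[XY model]\label{t:xy}
Let $\Delta\ge3$.
\begin{itemize}
\item[(i)] If $T>T_c(\Delta)$, Assumption~\ref{a:wsm} holds. Hence $\bbP_N[\gamma^{G_N}_{\rm LS}(T)\ge\gamma_T]\to1$ for some $\gamma_T>0$.
\item[(ii)] If $T\le T_c(\Delta)$, then $\gamma^{G_N}_{\rm LS}(T)\to0$ in probability.
\end{itemize}
\end{theorem}

As $\Delta\to\infty$, the ratio $T_c(\Delta)/\Delta$ tends to the mean-field value $1/2$ reached in \cite{BB,BBD25}. The spectral criterion of \cite{BB} does not reach $T_c(\Delta)$ at fixed degree.

\begin{corollary}[Potts models]\label{c:potts}
Let $S=\{1,\dots,q\}$, let $\alpha$ be uniform, and let $W(a,a')/T=-\beta\mathbf 1_{a=a'}$ with $\beta\in\R$ of either sign. Then Theorem~\ref{t:main} applies to every $\beta$ in the interior of the uniqueness regime.
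\end{corollary}

For the ferromagnet this is the range $\beta<\beta_u(q,\Delta)$ of \cite{Hag}, in which rapid mixing is due to \cite{BGPZ}. For $q\ge3$ and $\beta>\beta_u$, mixing on random regular graphs is exponentially slow \cite{COG}. Theorem~\ref{t:main} therefore also finds the exact threshold for a model with a first order transition. For the antiferromagnet it covers the full range $e^\beta>1-q/\Delta$ when $q=3$, by \cite{GGY}, and when $q\ge5$ and $\Delta$ is large in terms of $q$, by \cite{BBBR}.

Finally, for attractive interactions with bounded modes, the convexity criterion of \cite[Sections 1.3 and 4]{BBD25} remains sufficient at every large fixed degree.

\begin{corollary}[Large degrees]\label{c:large}
Let $n$ be a bounded measurable map from $S$ to a separable Hilbert space. Suppose that the mean-field renormalised potential $\psi\mapsto\frac{|\psi|^2}{2T}-\log\int e^{(\psi,n)/T}d\alpha$ is strongly convex. Then for all large enough $\Delta$, Theorem~\ref{t:main} applies to $W(a,a')=-(n(a),n(a'))/\Delta$.
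\end{corollary}

\subsection{Possible generalisations}

\begin{enumerate}
\item Boundedness of $W$ is used throughout. Hard constraints are not covered, and neither is the quadratic interaction between unbounded spins.
\item For the $O(n)$ model with $n\ge3$, Theorem~\ref{t:main} reduces the analogue of Theorem~\ref{t:xy}(i) to the statement that $b\theta<1$ implies uniqueness on the tree, which was conjectured in \cite{PS}.
\item On random regular graphs, repulsive models can mix rapidly beyond uniqueness \cite{GJM}. We do not know whether Assumption~\ref{a:wsm} is necessary for a uniform bound over \emph{all} regular graphs of large girth.
\item Our constants are far from optimal, and do not give the rate at which the log-Sobolev constant vanishes at a critical point.
\end{enumerate}

\section{Dilution of the interaction -- Proof of Theorem~\ref{t:main}}

In this section we reduce Theorem~\ref{t:main} to three propositions. Assumption~\ref{a:wsm} is in force and all graphs have maximum degree at most $\Delta$. Constants $C$ may change from line to line and may depend on $\alpha,W,T,\Delta$, but never on the graph.

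\subsection{Diluted measures and norms}

The kernel $K$ of \eqref{e:K} is bounded above and away from $0$. For $t\in[0,1]$ set $K_t=1-t+tK$. For edge parameters $t\in[0,1]^E$ and a bounded function $\Phi$ on $S^N$, define
\[
U^t(x)=\sum_{e=ij\in E}\log K_{t_e}(x_i,x_j),\qquad\nu[\Phi]\propto e^{\Phi}\,\pi^{\otimes N}.
\]
If $G$ is $\Delta$-regular the factors $h$ cancel, so that $m^G_T=\nu[U^{\mathbf 1}]$. In the last case of Theorem~\ref{t:main}, $h$ is constant and this identity holds for every $G$. At the other end, $U^{\mathbf 0}=0$.

Let $\pi_B$ denote integration of the spins in a set $B$ against $\pi$. The conditional expectation under $\nu[U^t]$ given the spins outside $B$ is $\E^t_BF=\pi_B(e^{U^t}F)/\pi_B(e^{U^t})$.

Let $x^{i,a}$ be the configuration $x$ with $x_i$ replaced by $a$, and let $D_i^aF(x)=F(x^{i,a})-F(x)$. For a set $A$ of vertices put
\[
\delta_AF=\sup_{x,(a_i)}\Big|\Big(\prod_{i\in A}D_i^{a_i}\Big)F(x)\Big|,\qquad\delta_\emptyset F=\sup|F| .
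\]
We abbreviate $\delta_{\{i\}}$ and $\delta_{\{i,j\}}$ to $\delta_i$ and $\delta_{ij}$. One has $\delta_{A\cup\{i\}}F\le2\delta_AF$. The identity $D_i^a(FF')(x)=F(x)D_i^aF'(x)+D_i^aF(x)\,F'(x^{i,a})$ gives the Leibniz bound
\begin{equation}\label{e:leibniz}
\delta_A(FF')\le\sum_{A'\subset A}\delta_{A'}F\;\delta_{A\setminus A'}F' .
\end{equation}
For a function $u$ and for a family of functions $w=(w_i)_{i\le N}$, define
\[
\|u\|=\max_j\sum_{A\ni j,\ |A|\le2}\delta_Au,\qquad
\fam w=\max_j\sum_{\substack{(i,A):\ |A|\le2\\ j\in A\cup\{i\}}}\delta_Aw_i .
\]
The second sum includes $A=\emptyset$, so $|w_i|\le\fam w$. By \eqref{e:leibniz}, the family $(w_iw_i')_i$ satisfies
\begin{equation}\label{e:algebra}
\fam{ww'}\le2\fam w\,\fam{w'} .
\end{equation}

\subsection{Removal of edges}

\begin{definition}
Let $E'\subset E$. For $s\in[0,1]$ let $t(s)$ equal $1-s$ on $E'$ and $1$ elsewhere, and put $U_s=U^{t(s)}$. We say that $E'$ is \emph{$(M,\varepsilon)$-removable} in $G$ if there are bounded functions $r_s,w_{s,i}$, continuous in $s$ for the uniform norm, such that
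\begin{equation}\label{e:removable}
\partial_sU_s=r_s+\sum_iw_{s,i},\qquad\E_i^{t(s)}w_{s,i}=0,\qquad\fam{w_s}\le M,\qquad\|r_s\|\le\varepsilon .
\end{equation}
\end{definition}

The first proposition is proven in Section~\ref{s:tree}. The point is that $M$ does not depend on $\varepsilon$.

\begin{proposition}\label{p:removable}
\begin{itemize}
\item[(i)] There is $M$ such that for every $\varepsilon>0$ there is $g$ with the following property. In a graph of girth larger than $g$, the set of all edges is $(M,\varepsilon)$-removable.
\item[(ii)] For every $g$ there is $M'$ such that for every $\varepsilon'>0$ there is $R_0\ge g$ with the following property. In an $R_0$-tree-like graph, any set formed by choosing one edge in each cycle of length at most $g$ is $(M',\varepsilon')$-removable.
\end{itemize}
\end{proposition}

The other two are proven in Section~\ref{s:entropy}. The last one is a version of the high temperature result of \cite{CMT} for general state spaces.

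\begin{proposition}\label{p:transport}
For every $M>0$ there is $C_M\ge1$ with the following property. Suppose that $E'$ is $(M,\varepsilon)$-removable and that $\|u_0\|+\varepsilon\le1/C_M$. Then there is a function $u_1$ such that
\[
\|u_1\|\le C_M(\|u_0\|+\varepsilon),\qquad\AT(\nu[U_0+u_0])\le C_M\big(1+\AT(\nu[U_1+u_1])\big).
\]
\end{proposition}

\begin{proposition}\label{p:weak}
There is a universal $\varepsilon_0\in(0,1]$ such that $\|\Phi\|\le\varepsilon_0$ implies $\AT(\nu[\Phi])\le2$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Take $M$ from Proposition~\ref{p:removable}(i), put $\varepsilon=\varepsilon_0/(2C_M)$, and take the corresponding $g$. Then take $M'$ from Proposition~\ref{p:removable}(ii), put $\varepsilon'=\varepsilon/C_{M'}$, and take the corresponding $R_0$.

Let $G$ be $R_0$-tree-like and let $E'$ consist of one edge from each cycle of length at most $g$. Proposition~\ref{p:transport}, applied to $E'$ and $u_0=0$, produces $u_1$ with $\|u_1\|\le\varepsilon$. The graph $G\setminus E'$ has girth larger than $g$. Apply Proposition~\ref{p:transport} again, to all edges of this graph and starting from $u_1$. This produces $u_2$ with $\|u_2\|\le2C_M\varepsilon=\varepsilon_0$, and no edge is left. By Proposition~\ref{p:weak},
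\[
\AT(m^G_T)\le C_{M'}\big(1+C_M(1+\AT(\nu[u_2]))\big)\le C_{M'}(1+3C_M).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:lsi}]
Each one-site conditional law of $m^G_T$ has a log-density with respect to $\alpha$ of oscillation at most $\Delta\osc(W)/T$. The Holley--Stroock lemma and \eqref{e:AT} give (i). By convexity of the entropy, \eqref{e:AT} implies that one Glauber step contracts the relative entropy by the factor $1-1/(CN)$. The initial relative entropy is $O(N)$, so Pinsker's inequality gives (ii).
\end{proof}

\section{Estimates on the tree -- Proof of Proposition~\ref{p:removable}}\label{s:tree}

\subsection{Messages and dilution -- Proof of Lemma~\ref{l:equiv}}

A \emph{branch} of depth $R$ is a tree whose top vertex has one child, whose leaves are at distance $R$ from the top, and whose other vertices have $b$ children. Let $Z_R(a,\xi)$ be its partition function for the model \eqref{e:measure}, with top spin $a$ and leaf spins $\xi$. Let $\cM_R$ be the convex cone of mixtures $\int Z_R(\cdot,\xi)\,p(d\xi)$, where $p$ is a finite non-zero measure. Conditioning on the spins at distance $R$ shows that $\cM_{R+1}\subset\cM_R$. Moreover
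\begin{equation}\label{e:closed}
h_1,\dots,h_b\in\cM_R\quad\Longrightarrow\quad\int e^{-W(\cdot,a')/T}\,h_1(a')\cdots h_b(a')\,\alpha(da')\in\cM_{R+1}.
\end{equation}
Set $\eta_R=\sup\{\osc\log(h/h'):h,h'\in\cM_R\}$. It suffices to take this supremum over the functions $Z_R(\cdot,\xi)$, whose logarithms have oscillation at most $\osc(W)/T$. We claim that
\begin{equation}\label{e:eta}
\epsilon_R\le\Delta\eta_R,\qquad\eta_{R+1}\le C\epsilon_R .
\end{equation}
Indeed, the law of the root is proportional to $h_1\cdots h_\Delta\,\alpha$ with $h_k=Z_R(\cdot,\xi_k)$, which gives the first bound. For the second, compare two such laws with the same $h_\Delta$ and divide by $h_\Delta$. The probability measures proportional to $h_1\cdots h_b\,\alpha$ are then within $C\epsilon_R$ of each other in total variation. Integrating $e^{-W/T}$ against them gives the claim.

Suppose for the rest of this subsection that $\epsilon_R\to0$. The $R$-th iterate of the map in \eqref{e:bethe}, applied to any bounded positive function, lies in $\cM_R$. These cones are nested and $\eta_R\to0$. Hence the normalised iterates converge uniformly to a solution $h$. Every solution belongs to all the $\cM_R$, so $h$ is unique up to scaling.

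Now give a branch of depth $R$ the single-spin measure $\pi$ and edge weights $K_{t_e}$, with arbitrary $t_e\in[0,1]$, and fix the leaf spins. Its partition function, viewed as a function $f$ of the top spin and normalised by $\pi(f)=1$, is called a \emph{message} of depth $R$. With $t$ the parameter of the top edge, the messages of depth $1$ are the $K_t(\cdot,\xi)$, and the others are given recursively by
\begin{equation}\label{e:recursion}
f=1-t+t\,\frac{K(f^{(1)}\cdots f^{(b)})}{\pi(f^{(1)}\cdots f^{(b)})}.
\end{equation}

\begin{lemma}\label{l:messages}
Let $\vartheta>\theta$. The following bounds hold uniformly in the edge parameters and the leaf spins.
\begin{itemize}
\item[(i)] Every message of depth $R$ satisfies $|\log f|\le\eta_R$.
\item[(ii)] Changing one leaf spin changes a message of depth $R$ by at most $C_\vartheta\vartheta^R$ in the uniform norm.
\end{itemize}
\end{lemma}

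\begin{proof}
We show by induction that $hf\in\cM_R$. By \eqref{e:K}, \eqref{e:closed} and \eqref{e:recursion}, the function $hf$ is a convex combination of $h$ and of an element of $\cM_R$, and this is also true for $R=1$. Since $h\in\cM_R$, the claim follows. Thus $\osc\log f\le\eta_R$, and $\pi(f)=1$ gives (i).

For (ii), let $f_k,f_k'$ be the two messages of depth $k$ on the path from the modified leaf to the top. Let $f_*$ be the product of the other $b-1$ messages entering the next step. Then
\[
f_{k+1}-f'_{k+1}=tKv_k,\qquad v_k=\frac{f_*f_k}{\pi(f_*f_k)}-\frac{f_*f'_k}{\pi(f_*f'_k)},\qquad\pi(v_k)=0 .
\]
Because $\pi(f_k-f_k')=0$, we can write
\[
v_k=\frac{f_*(f_k-f_k')}{\pi(f_*f_k)}-\frac{f_*f_k'\;\pi\big((f_*-1)(f_k-f_k')\big)}{\pi(f_*f_k)\,\pi(f_*f_k')} .
\]
By (i), $\|v_k\|_{L^2(\pi)}\le(1+C\eta_k)\|f_k-f_k'\|_{L^2(\pi)}$. Each step thus multiplies the $L^2$ distance by at most $\theta(1+C\eta_k)$, which is eventually less than $\vartheta$. In the last step we use that $K$ is bounded from $L^2(\pi)$ to the uniform norm.
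\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:equiv}]
Existence and uniqueness of $h$ were shown above. If $b\theta<1$, choose $\vartheta\in(\theta,1/b)$ and change the leaves one at a time. Lemma~\ref{l:messages} gives $\eta_R\le C(b\vartheta)^R$, hence Assumption~\ref{a:wsm}.

Suppose now that $\omega=b\theta\ge1$. The operator $K$ is compact and self-adjoint, so it has a mean zero eigenfunction $\varphi$ with eigenvalue $\pm\theta$. This function is bounded, and we normalise it by $\|\varphi\|_\infty=1$. Let $\Psi(f)=K(f^b)/\pi(f^b)$. For $v$ of mean zero with $\|v\|_\infty\le1/2$,
\[
\Psi(1+v)=1+bKv+O(\|v\|_\infty^2),\qquad\|(bK)^nv\|_\infty\le C\omega^n\|v\|_\infty,
\]
and the remainder has mean zero. Fix $R$, put $\sigma=c/\sum_{k=0}^R\omega^k$, and let $1+v_n=\Psi^n(1+\sigma\varphi)$. If $c>0$ is a small enough constant, induction on $n\le R$ gives
\[
\|v_n-\sigma(\pm\omega)^n\varphi\|_\infty\le C\sum_{k<n}\omega^{n-k}(2\sigma\omega^k)^2\le4Cc\,\sigma\omega^n\le\tfrac12\sigma\omega^n .
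\]
Since $h(1+v_R)\in\cM_R$, we obtain $\eta_R\ge c'/\sum_{k=0}^R\omega^{-k}$. If $\omega>1$ this contradicts $\eta_R\to0$. If $\omega=1$ it rules out Assumption~\ref{a:wsm}, by \eqref{e:eta}.
\end{proof}

\subsection{Decomposition around one edge}

We return to Assumption~\ref{a:wsm} and fix $\vartheta\in(\theta,1/b)$. A \emph{core} is a single edge or a cycle. Let $\Gamma$ be the infinite $\Delta$-regular graph obtained by attaching trees to a core, and let $|i|$ be the distance from $i$ to the core. Each vertex has at most $b$ children. In this subsection, functions depend on finitely many spins of $\Gamma$ and on the edge parameters $t$. We write $\bar\delta_A=\sup_t\delta_A$, and
\[
\cN_k(F)=\sum_{|A|=k}\bar\delta_AF,\qquad\|F\|_*=\cN_0(F)+\cN_1(F)+\cN_2(F).
\]

\begin{lemma}\label{l:local}
For every $g\ge2$ there is $C(g)$ such that for every $\varepsilon>0$ there is $R$ with the following property. If the core has at most $g$ vertices and $e=jj'$ is one of its edges, then
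\begin{equation}\label{e:local}
\partial_{t_e}\log K_{t_e}(x_j,x_{j'})=r+\sum_{|i|<R}w_i,\qquad\E^t_iw_i=0,
\end{equation}
with $\sum_i\|w_i\|_*\le C(g)$ and $\cN_1(r)+\cN_2(r)\le\varepsilon$. The functions $r,w_i$ depend only on the spins and parameters within distance $R$ of the core, and they are continuous in $t$ for the uniform norm.
\end{lemma}

\begin{proof}
\emph{Step 1: blocks.} Let $\ell\ge1$ and let $L\ge2\ell$ be a multiple of $\ell$, both to be chosen. For $n\ge1$ set
\[
\Sigma_n=\{i:\ |i|>0,\ |i|+n\ell\in L\Z\}.
\]
We partition the complement of $\Sigma_{n+1}$ into blocks. Each $z\in\Sigma_{n+1}$ is the \emph{upper boundary} of one block, made of its descendants at distances $1,\dots,L-1$. The remaining block contains the core and everything above the first level of $\Sigma_{n+1}$. The vertices of $\Sigma_{n+1}$ immediately below a block form its \emph{lower boundary}. No edge joins two different blocks, so the operators $\E^t_B$ commute.

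Let $F_0$ be the left-hand side of \eqref{e:local}, which is bounded uniformly in $t$. Define
\[
F_{n+1}=\Big(\prod_B\E^t_B\Big)F_n,
\]
where the product is over the blocks of the complement of $\Sigma_{n+1}$. Only finitely many factors act non-trivially. For $n\ge1$, the function $F_n$ depends only on spins of $\Sigma_n$ within distance $nL$ of the core.

Let $n\ge1$ and put $B^\circ=B\cap\Sigma_n$. As $\Sigma_n$ and $\Sigma_{n+1}$ are disjoint, these sets cover $\Sigma_n$. When $B^\circ$ is not empty, it is a full level of $B$. It lies at distance $L-\ell$ above the lower boundary, and at distance $\ell$ below the upper boundary if there is one.

\medskip\noindent\emph{Step 2: one block.} Let $\mu_B^\xi$ be the law of the spins in $B^\circ$ given the boundary spins $\xi$ of $B$. Let $\tau(z,B)$ be the largest total variation distance produced by changing $\xi_z$, the supremum being over all $\xi$ and $t$.

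If $z$ is the upper boundary, the unnormalised density of $\mu_B^\xi$ depends on $\xi_z$ only through a product of $b$ messages of depth $\ell$, with leaves in $B^\circ$. Hence $\tau(z,B)\le C\eta_\ell$ by Lemma~\ref{l:messages}(i). If $z$ is in the lower boundary, the unnormalised density depends on $\xi_z$ only through one message of depth $L-\ell$, evaluated at the ancestor of $z$ in $B^\circ$. Hence $\tau(z,B)\le C\vartheta^{L-\ell}$ by Lemma~\ref{l:messages}(ii). The lower boundary has at most $gb^L$ vertices. Choosing first $\ell$ and then $L$ large, we obtain
\begin{equation}\label{e:half}
\sum_z\tau(z,B)\le C\eta_\ell+Cg\,b^\ell(b\vartheta)^{L-\ell}\le\tfrac12 .
\end{equation}
From now on constants may depend on $g,\ell,L$, but not on $n$ or $\varepsilon$.

\medskip\noindent\emph{Step 3: contraction.} Let $P_B$ be signed measures on the spaces $S^{B^\circ}$. Suppose that $P_{B_1},\dots,P_{B_m}$ have total mass zero and positive parts of masses $c_1,\dots,c_m$, and that all the others are probability measures. Then
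\begin{equation}\label{e:signed}
\Big|\int F_n\,d\bigotimes_BP_B\Big|\le c_1\cdots c_m\sum_{i_1\in B_1^\circ,\dots,i_m\in B_m^\circ}\bar\delta_{\{i_1,\dots,i_m\}}F_n .
\end{equation}
To see this, write each $P_{B_k}$ as $c_k$ times a difference of two probability measures, and change the spins of $B_k^\circ$ one at a time.

We have $F_{n+1}(\xi)=\int F_n\,d\bigotimes_B\mu_B^\xi$. Take differences at the vertices of a set $A\subset\Sigma_{n+1}$ with $1\le|A|\le3$. The Leibniz rule gives one term for each map $\phi$ assigning to every $z\in A$ one of its two adjacent blocks. In this term, the factor $\mu_B^\xi$ is differenced at the vertices of $\phi^{-1}(B)$, possibly at a modified boundary condition. If $\phi^{-1}(B)$ is empty, the factor is a probability measure. Otherwise it has mass zero and positive part at most $4$. If $\phi^{-1}(B)=\{z\}$, the positive part is at most $\tau(z,B)$.

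Apply \eqref{e:signed} and sum over all $A$ of size $k$. For a given set $\{i_1,\dots,i_k\}$, the injective maps $\phi$ contribute a total coefficient at most $2^{-k}$, by \eqref{e:half}. The other maps produce only sets of size $m<k$, each with a bounded total coefficient, since blocks have bounded size. Therefore
\[
\cN_k(F_{n+1})\le2^{-k}\cN_k(F_n)+C\sum_{1\le m<k}\cN_m(F_n),\qquad k=1,2,3 .
\]
The function $F_1$ is bounded and depends on a bounded number of spins. It follows that
\begin{equation}\label{e:decay}
\cN_1(F_n)+\cN_2(F_n)+\cN_3(F_n)\le C2^{-n}.
\end{equation}

\medskip\noindent\emph{Step 4: splitting the increments.} Order the blocks that act on $F_n$. Then
\[
F_n-F_{n+1}=\sum_Bw_B,\qquad w_B=(1-\E_B^t)\prod_{B'<B}\E^t_{B'}F_n,\qquad\E_B^tw_B=0 .
\]
For $n\ge1$, the value $w_B(x)$ is the integral of $F_n$ against a product measure. Its factors are $\mu_{B'}^x$ for $B'<B$, Dirac masses for $B'>B$, and a Dirac mass minus $\mu_B^x$ for $B$ itself. The last factor has mass zero, and each factor depends only on the spins in its block and on the boundary of that block. Take differences at a set $A$ with $|A|\le2$ and expand as in Step~3. Each term is bounded by \eqref{e:signed} with $1\le m\le3$. The blocks $B_1,\dots,B_m$ include $B$, and every vertex of $A$ lies in or next to one of them. So a given set $\{i_1,\dots,i_m\}$ arises from a bounded number of pairs $(B,A)$, and \eqref{e:decay} gives
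\begin{equation}\label{e:wB}
\sum_B\|w_B\|_*\le C2^{-n}.
\end{equation}
This also holds for $n=0$, where the only term is $F_0-F_1$.

It remains to pass from blocks to sites. Let $J_B$ be the product of the weights $K_{t_{e'}}$ over the edges $e'$ meeting $B$, so that $\pi_B(J_Bw_B)=0$. Order the vertices of $B$ and set
\[
w_{B,i}=J_B^{-1}(1-\pi_i)\prod_{i'\in B,\ i'<i}\pi_{i'}(J_Bw_B),\qquad i\in B .
\]
Then $\sum_{i\in B}w_{B,i}=w_B$. Also $\pi_i(J_Bw_{B,i})=0$, which means that $\E_i^tw_{B,i}=0$. The norm $\|\cdot\|_*$ is submultiplicative by \eqref{e:leibniz}, it does not increase under $\pi_i$, and $\|J_B^{\pm1}\|_*\le C$. Hence $\sum_i\|w_{B,i}\|_*\le C\|w_B\|_*$.

Finally choose $n_0$ with $C2^{-n_0}\le\varepsilon$ in \eqref{e:decay}. Set $r=F_{n_0}$ and $R=n_0L$, and let $w_i$ be the sum of the $w_{B,i}$ over the steps $n<n_0$. By \eqref{e:wB}, $\sum_i\|w_i\|_*$ is bounded independently of $n_0$. All the operations used are continuous in $t$.
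\end{proof}

\subsection{Summation over the edges}

\begin{proof}[Proof of Proposition~\ref{p:removable}]
We first transfer Lemma~\ref{l:local} to $G$. Suppose that the $R$-neighbourhood of a core in $G$ contains no cycle, except the core itself if it is one. Embed this neighbourhood in $\Gamma$, and put $t=0$ on all edges of $\Gamma$ outside the image. The spins outside the image are then decoupled, and we integrate \eqref{e:local} over them against $\pi$. The terms $w_i$ with $i$ outside the image vanish, because $\E^t_i=\pi_i$ for these vertices. The other terms satisfy $\E_i^tw_i=0$ in $G$, since all neighbours of a vertex with $|i|<R$ lie in the neighbourhood. No $\delta_A$ increases.

\emph{(ii)} Apply Lemma~\ref{l:local} with $g$ and $\varepsilon'$, and put $R_0=R+g$. In an $R_0$-tree-like graph, the $R$-neighbourhoods of the cycles of length at most $g$ are disjoint and contain no further cycle. Summing the negatives of the decompositions \eqref{e:local} over the chosen edges gives \eqref{e:removable} with $M'=C(g)$.

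\emph{(i)} Here the cores are edges and their neighbourhoods overlap. Apply Lemma~\ref{l:local} with core size $2$ and error $\varepsilon/\Delta$, and suppose that the girth is larger than $g=2R+2$. The automorphisms of the $R$-neighbourhood of $e$ in $\Gamma$ act jointly on vertices, spins and parameters, and they preserve the left-hand side of \eqref{e:local}. After averaging the decomposition over this finite group, the bounds of the lemma still hold, and the quantities
\[
a(j)=\sum_{\substack{(i,A):\ |A|\le2\\ j\in A\cup\{i\}}}\bar\delta_Aw_i,\qquad a'(j)=\sum_{A\ni j,\ |A|\le2}\bar\delta_Ar
\]
depend only on $k=|j|$. This is the reason for including the supremum over $t$ in $\bar\delta_A$. Denote them by $a_k,a_k'$. There are $2b^k$ vertices with $|j|=k$, so
\[
\sum_k2b^ka_k\le3C(2),\qquad\sum_k2b^ka'_k\le2\varepsilon/\Delta .
\]
Transfer this decomposition to every edge of $G$, change its sign, and sum. A vertex of $G$ is at distance $k$ from at most $\Delta b^k$ edges. Thus \eqref{e:removable} holds with
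\[
\fam{w_s}\le\sum_k\Delta b^ka_k\le\tfrac32\Delta\,C(2)=:M,\qquad\|r_s\|\le\sum_k\Delta b^ka_k'\le\varepsilon.\qedhere
\]
\end{proof}

\section{Entropy along a jump process -- Proof of Propositions~\ref{p:transport} and~\ref{p:weak}}\label{s:entropy}

Let $q_i=q_{s,i}$ be bounded non-negative functions on $S^N$ with $\pi_iq_i=1$, continuous in $s$ for the uniform norm. Consider the process in which each spin $x_i$ is replaced, at rate $\lambda$, by a value with law $q_i(x^{i,a})\pi(da)$. Densities with respect to $\pi^{\otimes N}$ evolve according to
\begin{equation}\label{e:forward}
\partial_sf=\lambda\sum_i(q_i\,\pi_if-f).
\end{equation}
This is a linear equation with bounded coefficients in the space of bounded measurable functions. If $f$ is initially bounded above and away from $0$, it remains so on finite time intervals. All densities below are of this kind, which justifies differentiating under the integrals. By dominated convergence, it suffices to prove \eqref{e:AT} for $F$ bounded away from $0$.

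\subsection{Evolution of the conditional entropies}

Let $\rho=\rho_s$ and $\nu=\nu[\Phi_s]$ be two probability measures whose densities solve \eqref{e:forward}. Let $F=d\rho/d\nu$ and $F_j=\E_{\nu_j}[F]$. The function $F_j$ is the relative density of the marginals of $\rho$ and $\nu$ on the spins other than $j$. Set
\[
\cH=\E_\nu[F\log F],\qquad\cD_j=\E_\nu[\ent_{\nu_j}(F)]=\cH-\E_\nu[F_j\log F_j],\qquad\cD=\sum_j\cD_j .
\]

\begin{lemma}\label{l:entropy}
Suppose that $\|\Phi_s\|\le\Lambda$ and $q_i\le\Lambda$ for all $i$. Then $\partial_s\cH\le0$ and
\[
\partial_s\cD\le\partial_s\cH+C_\Lambda\,\lambda\,\zeta\,\cD,\qquad\zeta=\max_j\sum_{i\ne j}\big(\delta_jq_i+\delta_iq_j+\delta_{ij}\Phi_s\big),
\]
where $C_\Lambda$ depends only on $\Lambda$.
\end{lemma}

\begin{proof}
By rescaling time we may take $\lambda=1$. Let $Q_i$ denote expectation over a pair $(x,y)$, where $x$ has law $\nu$ and $y$ is obtained from $x$ by one jump at $i$. For a fixed test function $\psi$,
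\[
(\partial_s\rho)(\psi)=\sum_iQ_i\big[F(x)(\psi(y)-\psi(x))\big],\qquad(\partial_s\nu)(\psi)=\sum_iQ_i\big[\psi(y)-\psi(x)\big].
\]
We have $\partial_s\cH=(\partial_s\rho)(\log F)-(\partial_s\nu)(F)$, so that
\begin{equation}\label{e:dH}
\partial_s\cH=-\sum_i\mathcal I_i,\qquad\mathcal I_i=Q_i\Big[F(x)\log\frac{F(x)}{F(y)}-F(x)+F(y)\Big]\ge0 .
\end{equation}
Likewise the derivative of $\E_\nu[F_j\log F_j]$ is $(\partial_s\rho)(\log F_j)-(\partial_s\nu)(F_j)$. With $Y=F/F_j$, subtraction gives
\[
\partial_s\cD_j=\sum_iQ_i\Big[F(x)\log\frac{Y(y)}{Y(x)}-(F-F_j)(y)+(F-F_j)(x)\Big].
\]
The term $i=j$ equals $-\mathcal I_j$, since then $F_j(x)=F_j(y)$. These terms add up to $\partial_s\cH$. For $i\ne j$ we use $\log v\le v-1$ and $F-F_j=F_j(Y-1)$. The $i$-th term is then at most
\[
X_{ij}=Q_i\big[(F_j(x)-F_j(y))\,(Y(y)-1)\big].
\]
It remains to prove that
\begin{equation}\label{e:cross}
X_{ij}\le C_\Lambda(\delta_jq_i+\delta_{ij}\Phi_s)(\cD_i+\cD_j).
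\end{equation}

The configurations $x$ and $y$ agree outside $i$, and their joint law is
\[
\kappa\;\nu(dy)\,\pi(dx_i),\qquad\kappa=q_i(y)\,e^{\Phi_s(x)-\Phi_s(y)} .
\]
Integrate first over the common spin $x_j=y_j$, with respect to $\nu_j(\cdot\,|y)$. The factor $F_j(x)-F_j(y)$ does not depend on this spin, and $Y(y)-1$ has mean zero. The oscillation of $\kappa$ in this spin is at most $C_\Lambda(\delta_jq_i+\delta_{ij}\Phi_s)$. With $\tau=\E_{\nu_j}|Y-1|\le2$, we get
\[
X_{ij}\le C_\Lambda(\delta_jq_i+\delta_{ij}\Phi_s)\int|F_j(x)-F_j(y)|\,\tau(y)\,\nu(dy)\pi(dx_i).
\]
Put $v=|\sqrt{F_j(x)}-\sqrt{F_j(y)}|$. The integrand is at most
\[
\Big(2v\sqrt{F_j(y)}+v^2\Big)\tau(y)\le F_j(y)\tau(y)^2+3v^2 .
\]
Pinsker's inequality gives $\E_\nu[F_j\tau^2]\le2\cD_j$. Since $F_i(x)=F_i(y)$,
\[
v\le\sum_{k\in\{i,j\}}\Big(\big|\sqrt F-\sqrt{F_k}\big|(x)+\big|\sqrt F-\sqrt{F_k}\big|(y)\Big).
\]
Under $\nu(dy)\pi(dx_i)$ the law of $x$ is at most $e^\Lambda\nu$. The squared Hellinger distance is bounded by the relative entropy, so $\E_\nu[(\sqrt F-\sqrt{F_k})^2]\le\cD_k$. The integral of $v^2$ is therefore at most $C_\Lambda(\cD_i+\cD_j)$, which proves \eqref{e:cross}.
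\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:weak}]
Let $\|\Phi\|\le1$. Take $\lambda=1$, and let $q_i=(\int e^{D_i^a\Phi}\pi(da))^{-1}$ be the conditional densities of $\nu=\nu[\Phi]$. Then $\nu$ is stationary, $q_i\le e$, and $\delta_jq_i\le C\delta_{ij}\Phi$ for $j\ne i$. Thus $\zeta\le C\|\Phi\|$ with a universal constant. Jensen's inequality gives
\[
\mathcal I_i=\E_\nu\big[F\log F-F_i\,\E_{\nu_i}[\log F]\big]\ge\cD_i,
\]
so $\cD\le-\partial_s\cH$. If $\varepsilon_0$ is small, Lemma~\ref{l:entropy} yields $\partial_s\cD\le\partial_s\cH+\frac12\cD\le\frac12\partial_s\cH$. Hence $\cH(0)-\cH(s)\le2\cD(0)$. For fixed $N$ the process satisfies Doeblin's condition, because the $q_i$ are bounded below. So $F\to1$ uniformly and $\cH(s)\to0$ as $s\to\infty$.
\end{proof}

\subsection{The renormalised potential}

Assume \eqref{e:removable}. Let $p_i=e^{U_s}/\pi_i(e^{U_s})$ be the one-site conditional densities of $\nu[U_s]$, and choose
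\begin{equation}\label{e:rates}
\lambda=2M,\qquad q_i=p_i\,(1+w_{s,i}/\lambda).
\end{equation}
Then $q_i\ge0$, and $\pi_iq_i=1$ because $\E_i^{t(s)}w_{s,i}=0$. In the rest of this section constants may depend on $M$, but not on $\varepsilon$. Each $p_i$ is bounded and depends only on $x_i$ and its neighbours. By \eqref{e:algebra}, $\fam q\le C$.

Write the solution of \eqref{e:forward} started from $e^{U_0+u_0}$ as $e^{U_s+u_s}$. The next lemma says that the process follows the diluted measures.

\begin{lemma}\label{l:tracking}
There is $C_1$, depending only on $M$ and the model, with the following property. If $C_1(\|u_0\|+\varepsilon)\le1/2$, then $\|u_s\|\le C_1(\|u_0\|+\varepsilon)$ for all $s\in[0,1]$.
\end{lemma}

\begin{proof}
We drop the index $s$. Dividing \eqref{e:forward} by $e^{U+u}$ gives
\[
\partial_s(U+u)(x)=\sum_i\Big[(\lambda+w_i(x))\int p_i(x^{i,a})\,e^{D_i^au(x)}\,\pi(da)-\lambda\Big].
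\]
By \eqref{e:removable} the terms $\sum_iw_i$ cancel, and we are left with the Hamilton--Jacobi equation
\begin{equation}\label{e:HJ}
\partial_su=-r+\sum_i\int c_i^a\,\big(e^{D_i^au}-1\big)\,\pi(da),\qquad c_i^a(x)=(\lambda+w_i(x))\,p_i(x^{i,a})\ge0 .
\end{equation}
By \eqref{e:algebra}, $\fam{c^a}\le C$ uniformly in $a$.

We work on an initial time interval on which $\|u\|\le1$. Fix a set $A$ with $|A|\in\{1,2\}$ and values $(a_j)_{j\in A}$. Write $D_j=D_j^{a_j}$ and $D_A=\prod_{j\in A}D_j$, and let $\varphi=D_Au$. We apply $D_A$ to the $(i,a)$ term of \eqref{e:HJ}. Put $v=D_i^au$, so that $|v|\le\delta_iu\le1$. Then $|e^v-1|\le C\delta_iu$, and $\delta_je^v\le C\delta_{ij}u$ for $j\ne i$.

If $i\notin A$, the Leibniz rule gives
\[
\big|D_A[c_i^a(e^v-1)]-c_i^aD_Ae^v\big|\le C\sum_{\emptyset\ne A'\subset A}\delta_{A'}c_i^a\;\delta_{(A\setminus A')\cup\{i\}}u .
\]
Moreover
\begin{align*}
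D_je^v&=e^v\big(e^{D_jv}-1\big),\\
D_jD_ke^v&=e^{v+D_jv+D_kv}\big(e^{D_jD_kv}-1\big)+e^v\big(e^{D_jv}-1\big)\big(e^{D_kv}-1\big).
\end{align*}
In each line, the first term on the right is a bounded positive multiple of $D_Av=D_i^a\varphi$. The last term of the second line is bounded by $C\delta_{ij}u\,\delta_{ik}u$.

If $i\in A$, we simply use $\delta_A\le2\delta_{A\setminus\{i\}}$. This bounds the term by $C\delta_iu$ when $A=\{i\}$, and by $C(\delta_{ik}u+\delta_kc_i^a\,\delta_iu)$ when $A=\{i,k\}$.

Altogether,
\[
\partial_s\varphi=\sum_{i\notin A}\int\tilde c_i^{\,a}\,D_i^a\varphi\;\pi(da)+\text{remainder},
\]
with bounded rates $\tilde c_i^{\,a}\ge0$. The remainder is bounded in absolute value by
\[
\mathcal R_A=\delta_Ar+C\delta_Au+C\int\sum_i\sum_{\emptyset\ne A'\subset A\setminus\{i\}}\delta_{A'}c_i^a\;\delta_{(A\setminus A')\cup\{i\}}u\;\pi(da)+C\,\mathbf 1_{A=\{j,k\}}\sum_{i\notin A}\delta_{ij}u\,\delta_{ik}u,
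\]
where the last term is present only when $|A|=2$. The operator acting on $\varphi$ is a Markov generator. By the maximum principle,
\begin{equation}\label{e:max}
\delta_Au_s\le\delta_Au_0+\int_0^s\mathcal R_A\,ds' .
\end{equation}

We sum over the sets $A$ containing a fixed vertex $j$. The first, second and last terms of $\mathcal R_A$ contribute at most $\varepsilon$, $C\|u\|$ and $C\|u\|^2$. In the third term put $A''=(A\setminus A')\cup\{i\}$. This set has at most two elements, and the triple $(i,A',A'')$ determines $A$ up to two choices. There are two cases.
\begin{itemize}
\item If $j\in A'$, sum first over $A''\ni i$ and then over $(i,A')$. This gives at most $\|u\|\fam{c^a}$.
\item Otherwise $j\in A''$. Sum first over $A'$ and then over $(i,A'')$. This gives at most $2\fam{c^a}\|u\|$.
\end{itemize}
Thus \eqref{e:max} implies
\[
\|u_s\|\le\|u_0\|+\int_0^s\big(\varepsilon+C\|u_{s'}\|\big)\,ds' .
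\]
Gronwall's lemma gives the claimed bound, with $C_1=e^C$, as long as $\|u\|\le1$. This bound is at most $1/2$ and $s\mapsto\|u_s\|$ is continuous, so it holds on all of $[0,1]$.
\end{proof}

\subsection{Conclusion of the proof of Proposition~\ref{p:transport}}

\begin{proof}[Proof of Proposition~\ref{p:transport}]
Take $C_M\ge2C_1$, so that Lemma~\ref{l:tracking} applies and gives the bound on $\|u_1\|$. Let $F$ be a probability density with respect to $\nu[U_0+u_0]$, bounded above and away from $0$. Run the process \eqref{e:rates} from $\nu[U_0+u_0]$ and from $F\,\nu[U_0+u_0]$. At time $s$ the first law is $\nu[\Phi_s]$, with $\Phi_s=U_s+u_s$ and $\|\Phi_s\|\le C$. Also $\zeta\le2\fam q+\|\Phi_s\|\le C$. Lemma~\ref{l:entropy} gives
\[
\partial_s\cD\le\partial_s\cH+C_2\cD,\qquad\partial_s\cH\le0 .
\]
It follows first that $\cD(s)\le e^{C_2s}\cD(0)$, and then that
\[
\cH(0)-\cH(1)\le\cD(0)+C_2\int_0^1\cD(s)\,ds\le e^{C_2}\cD(0).
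\]
Since $\cH(1)\le\AT(\nu[\Phi_1])\,\cD(1)$, we conclude that $\cH(0)\le e^{C_2}\big(1+\AT(\nu[\Phi_1])\big)\cD(0)$. This is the claim, with $C_M=\max(2C_1,e^{C_2})$.
\end{proof}

\appendix

\section{XY model -- Proof of Theorem~\ref{t:xy}}

Let $\beta=1/T$. Here $h=1$, and $K$ multiplies the $k$-th Fourier coefficient by $I_k(\beta)/I_0(\beta)$. The even sequence $(e^{-\beta}I_k(\beta))_{k\in\Z}$ is the law of the difference of two independent Poisson variables. It is log-concave, because convolution preserves log-concavity. Hence $\theta=I_1(\beta)/I_0(\beta)$. This is the derivative of the strictly convex function $\log I_0$, so $b\theta<1$ exactly when $T>T_c(\Delta)$.

\begin{proof}[Proof of (i)]
Consider the positive even functions $f$ whose Fourier coefficients form a positive, summable, log-concave sequence. This class contains $K(\cdot,0)$ and is stable under products and under $K$. Put $\mathfrak m(f)=\hat f(1)/\hat f(0)$. Then $\mathfrak m(Kf)=\theta\,\mathfrak m(f)$, and $\hat f(k+1)\le\mathfrak m(f)\hat f(k)$ for $k\ge0$. For two functions of the class,
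\[
\widehat{f_1f_2}(1)=\sum_{k\ge0}\big[\hat f_1(k+1)\hat f_2(k)+\hat f_1(k)\hat f_2(k+1)\big]\le\big(\mathfrak m(f_1)+\mathfrak m(f_2)\big)\,\widehat{f_1f_2}(0),
\]
so $\mathfrak m$ is subadditive under products. When all spins at distance $R$ from the root $o$ equal $0$, we deduce that
\[
\E^0[\cos kx_o]\le\big(\Delta\theta(b\theta)^{R-1}\big)^k,\qquad k\ge1 .
\]

For any boundary condition $\xi$ one has $|\E^\xi[e^{\mathrm ikx_o}]|\le\E^0[\cos kx_o]$, an inequality of \cite{MMP}. We recall its proof, which uses Ginibre's duplication \cite{Gin}. Write the configurations with boundary conditions $0$ and $\xi$ as $x=u-v$ and $x'=u+v$, with $u=v=\xi/2$ on the boundary. For any phase $\psi$,
\begin{align*}
\cos(x_i-x_j)+\cos(x_i'-x_j')&=2\cos(u_i-u_j)\cos(v_i-v_j),\\
\cos kx_o-\cos(kx'_o-\psi)&=2\sin(ku_o-\psi/2)\sin(kv_o-\psi/2).
\end{align*}
Expanding the Boltzmann weight expresses $\E^0[\cos kx_o]-\E^\xi[\cos(kx_o-\psi)]$ as a sum of squares.

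Summing over $k\neq0$, the density of the root spin is within $C(b\theta)^R$ of $1$ for large $R$, uniformly in $\xi$. This is Assumption~\ref{a:wsm}, and Corollary~\ref{c:lsi}(i) concludes the proof.
\end{proof}

\begin{proof}[Proof of (ii)]
By Ginibre's inequality \cite{Gin}, the correlation $\E_{m^G_T}[\cos(x_i-x_j)]$ is non-negative and does not increase when edges are deleted. Keeping only a shortest path shows that it is at least $\theta^{{\rm dist}(i,j)}$. The log-Sobolev inequality implies the Poincar\'e inequality with the same constant. Apply the latter to $F=\sum_i\cos x_i$. By rotation invariance $F$ has mean zero and $\E_{m^G_T}[|\nabla F|^2]=N/2$, so
\[
\frac1{\gamma^G_{\rm LS}(T)}\ge\frac1N\sum_{i,j}\E_{m^G_T}[\cos(x_i-x_j)]\ge\frac1N\sum_{i,j}\theta^{{\rm dist}(i,j)} .
\]
For fixed $R$, the proportion of vertices of $G_N$ whose ball of radius $R$ is a tree tends to $1$ in probability. The right-hand side is thus at least $(1-o(1))\sum_{k=0}^R(b\theta)^k$. Since $b\theta\ge1$ and $R$ is arbitrary, the claim follows.
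\end{proof}

\section{Potts models and large degrees}

\begin{proof}[Proof of Corollary~\ref{c:potts}]
Here $h=1$ and $\theta(\beta)=|e^\beta-1|/(e^\beta+q-1)$. On each half-line this is strictly increasing in $|\beta|$. If $\beta$ is in the interior of the uniqueness regime, that regime contains some $\beta'$ with $\theta(\beta')>\theta(\beta)$. Lemma~\ref{l:equiv} gives $b\theta(\beta)<b\theta(\beta')\le1$, and hence Assumption~\ref{a:wsm}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:large}]
In this proof constants do not depend on $\Delta$. Strong convexity means that, for some $c>0$, the covariance of $n$ under the law proportional to $e^{(\psi,n)/T}\alpha$ is at most $(1-c)T$ for all $\psi$. For a probability measure $p$ put $h_p=\int e^{-W(\cdot,a')/T}p(da')$. Expanding the exponential gives, uniformly on $S$,
\[
\log h_p=\frac{(n,p(n))}{T\Delta}+O(\Delta^{-2}),\qquad\log\frac{h_p}{h_{p'}}=\frac{(n,p(n)-p'(n))}{T\Delta}+O(\Delta^{-2})\,\|p-p'\|_{\rm TV}.
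\]
Let $\mathcal P_0$ be the set of Dirac masses. Let $\mathcal P_{R+1}$ be the set of laws proportional to $h_{p_1}\cdots h_{p_b}\,\alpha$ with $p_k\in\mathcal P_R$. Let $d_R$ and $d_R'$ be the suprema of $|p(n)-p'(n)|$ and of $\|p-p'\|_{\rm TV}$ over $p,p'\in\mathcal P_R$.

Up to constants, two elements of $\mathcal P_{R+1}$ have log-densities of the form $(\psi,n)/T+O(1/\Delta)$ and $(\psi',n)/T+O(1/\Delta)$, with $|\psi-\psi'|\le d_R$. Their difference is $(\psi-\psi',n)/T+O(d_R'/\Delta)$. Along the linear interpolation between these log-densities, the covariance of $n$ is at most $(1-c+C/\Delta)T$. Differentiating along this interpolation gives
\[
d_{R+1}\le(1-c+C/\Delta)\,d_R+Cd_R'/\Delta,\qquad d'_{R+1}\le Cd_R+Cd_R'/\Delta .
\]
For large $\Delta$ the matrix of this system has spectral radius less than $1$, so $d_R'$ decays exponentially. Every $Z_{R+1}(\cdot,\xi)$ is proportional to some $h_p$ with $p\in\mathcal P_R$. Hence $\eta_{R+1}\le Cd_R'$, and \eqref{e:eta} gives Assumption~\ref{a:wsm}.
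\end{proof}

\end{document}
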